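\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bg}{\mathfrak{b}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\di}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ot}{\otimes}
\newcommand{\Gc}{\check G}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Bun}{\mathrm{Bun}}
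\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ad}{\operatorname{ad}}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mthm}{Main Theorem}

\begin{document}

\title{\Large\bf Feigin--Frenkel center and the spectrum\\
of the quantum Hitchin system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Segal--Sugawara vectors of a simple Lie algebra give rise to commuting
differential operators on the moduli space of principal bundles on a compact
Riemann surface. Etingof, Frenkel and Kazhdan conjectured that these operators
are diagonalized in the space of square integrable half-densities by compact
Hecke operators, and that the spectrum is described by opers with real
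monodromy. For every simple adjoint group and every curve of genus at least two
we prove that the Hecke operators are commuting compact normal operators with
zero common kernel. We also prove that the real opers form a discrete set and
that the Hilbert space is an orthogonal sum of finite-dimensional eigenspaces
labeled by real opers. The argument rests on the Toda equations satisfied by the
Hecke operators and on an operator version of the Schwarz lemma.
\end{abstract}

\section{Introduction}

Let $\g$ be a simple Lie algebra over $\CC$. Feigin and Frenkel \cite{ff}
identified the center $\z(\wh\g)$ of the affine vertex algebra at the critical
level with the algebra of functions on opers for the Langlands dual group on the
formal disc. Explicit generators of the center were found in \cite{cm},
\cite{ct} in type $A$ and by Molev \cite{m} in types $B$, $C$ and $D$. Much of
their interest comes from the commuting Hamiltonians which they produce. These
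are the Gaudin Hamiltonians on the projective line with marked points
\cite{ffr}, and the quantum Hitchin Hamiltonians on a curve of higher genus
\cite{bd}.

Once the Hamiltonians are constructed, the main problem is to find their
spectrum. For the Gaudin model on finite-dimensional modules the answer is given
by opers without monodromy \cite{ry}. For the Hitchin system the problem was
posed by Teschner \cite{t} and by Etingof, Frenkel and Kazhdan \cite{efk1},
\cite{efk2}. The expected answer, known as the analytic Langlands
correspondence, is given by opers with real monodromy. The Hamiltonians are
unbounded operators on a noncompact manifold, and so the existence of a spectral
decomposition is itself part of the problem. It was proposed in \cite{efk2} to
obtain it from certain integral operators, the Hecke operators, which were
conjectured to be compact. We prove this conjecture for complex curves of genus
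at least two without marked points.

To state the result, let $G$ be the adjoint group of $\g$ and $\Gc$ its simply
connected Langlands dual group. Fix a smooth connected projective curve $X$ of
genus $g\geqslant2$ and a square root of its canonical bundle $K$. Denote by
$\Bun$ the stack of $G$-bundles on $X$. Its canonical bundle $\Kc$ has the
fibers $\Kc_E=\det R\Gamma(X,\ad E)$. The stable bundles without nontrivial
automorphisms form a smooth quasi-projective variety $M$, open and dense in
$\Bun$ \cite{f2}. Let $\Hc$ be the Hilbert space of square integrable
half-densities on $M$, that is, of sections of
$|\Kc|=\Kc^{1/2}\ot\overline\Kc{}^{1/2}$.

Every element of $\z(\wh\g)$, placed at a point of $X$, defines a holomorphic
differential operator on $\Kc^{1/2}$. By \cite{bd}, these operators form the
algebra $\Ac=\CC[\Op(X)]$ of polynomial functions on the affine space of
$\Gc$-opers on $X$. An oper is called {\it real\/} if its monodromy
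representation is equivalent to its complex conjugate, taken with respect to the
split real form of $\Gc$.

For a dominant coweight $\la$ of $G$ and a point $x\in X$ with a local
coordinate, the {\it Hecke operator\/} is defined by
\begin{equation}\label{hecke}
\big(H_\la(x)\,\psi\big)(E)=\int\psi(E'),
\end{equation}
with the integral taken over the modifications $E'$ of $E$ of type $\la$ at $x$;
see \cite{bk}, \cite{efk2} and Sec.~\ref{subsec:int}. We set $\la^*=-w_0\la$,
where $w_0$ is the longest element of the Weyl group.

\begin{mthm}
{\rm(i)}\quad Every bounded subset of $\Op(X)$ contains only finitely many real
opers.\par\noindent
{\rm(ii)}\quad For $\psi\in\Hc$ the integrals \eqref{hecke} converge absolutely
almost everywhere. They define pairwise commuting bounded operators on $\Hc$
with $H_\la(x)^*=H_{\la^*}(x)$. The operators with $\la\ne0$ are compact and
their common kernel is zero.\par\noindent
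{\rm(iii)}\quad There is an orthogonal decomposition
$\Hc=\wh\bigoplus_\chi\Hc_\chi$ over the real opers $\chi$, where
$\dim\Hc_\chi<\infty$ and $a\,\psi=a(\chi)\,\psi$ for all $a\in\Ac$ and
$\psi\in\Hc_\chi$, in the sense of distributions.\par\noindent
{\rm(iv)}\quad Each $\Hc_\chi$ is spanned by joint eigenvectors of the Hecke
operators. The eigenvalues are $c_\la\be_\la(x)$, where $\be_\la$ is the pairing
\eqref{beta} of the developing sections of $\chi$ and of its dual oper, and the
constant $c_\la\ne0$ depends only on $G$ and $\la$.
\end{mthm}

Part (ii) is the compactness conjecture of \cite{efk2} in our setting. Parts
(iii) and (iv) give one half of the conjectured description of the spectrum. We
do not prove the other half, which asserts that $\Hc_\chi\ne0$ for every real
oper, and we do not compute $\dim\Hc_\chi$. Marked points and other local fields
are not considered.

Compactness was proved for $PGL_2$ on the projective line with marked points in
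\cite{efk3}; see also \cite{kl} for genus one. As far as we know, for
$g\geqslant2$ even the boundedness of the Hecke operators was open. Part (i) for
$\Gc=SL_2$ is due to Faltings \cite{f1}, and the more general
Proposition~\ref{prop:disc} below is, for this group, a case of a theorem of
Baba \cite{ba}. Our proof is different from theirs.

The proof has three main steps. First we show that all products of Hecke
operators are defined on test functions. This is a bound for log discrepancies,
which we obtain with the use of arcs in the spirit of \cite{elm}. Related
convergence problems for bundles of rank two were studied in \cite{bkp}. Next we
derive from the results of Beilinson and Drinfeld that the Hecke operators
satisfy the Toda equations in the variable $x$. The idea of getting differential
equations for Hecke operators from \cite{bd} is due to \cite{efk2}, where linear
equations were obtained. Finally, we prove a version of the Ahlfors--Schwarz
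lemma \cite{ah} for operator solutions of the Toda equations. It bounds the
Hecke operators, and its scalar case leads to the discreteness of the set of
real opers and to the decay of the eigenvalues.

\section{Opers and Toda equations}

Let $n$ be the rank of $\g$ and let $e_i,h_i,f_i$ be Chevalley generators of the
Lie algebra of $\Gc$. Denote by $\check B$ the Borel subgroup, by $\bg$ its Lie
algebra and by $\check N$ its unipotent radical. The simple roots and
fundamental weights of $\Gc$ are $\al_i$ and $\om_i$, and
$\om_{i^*}=\om_i^*$. Let $r$ be the linear function on weights with
$r(\al_i)=1$, and set $r_i=r(\om_i)$. We have
\begin{equation}\label{mij}
2\om_i-\al_i=\sum_{j\ne i}m_{ij}\,\om_j,\qquad
\sum_{j\ne i}m_{ij}\,r_j=2r_i-1,
\end{equation}
where $m_{ij}>0$ if the nodes $i$ and $j$ are adjacent and $m_{ij}=0$ otherwise.
The irreducible module $V_\la$ has a Hermitian form $(\ ,\ )$, linear in the
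first argument, for which $e_i^\dagger=f_i$ and the highest vector $v_\la$ has
norm $1$. A subscript $\om_i$ will be shortened to $i$.

\subsection{Developing sections}

We recall some standard facts; see \cite[Sec.~3.1]{bd}. Set
$p_{-1}=f_1+\dots+f_n$. In a local coordinate $t$, with $\di=\di_t$, an oper is
a connection $\di+A$ with holomorphic $A\in p_{-1}+\bg$, taken up to gauge
transformations with values in $\check N$. It has a unique canonical form
$A=p_{-1}+\sum_jq_j\,p_j$, where $p_1,\dots,p_n$ are the usual homogeneous
vectors spanning the Kostant slice, of principal degrees $d_j-1$. The set
$\Op(X)$ is an affine space over $\bigoplus_jH^0(X,K^{d_j})$. The {\it dual
oper\/} $\chi^*$ is the image of $\chi$ under the diagram automorphism
$i\mapsto i^*$.

If $\Phi^{-1}\di\Phi=A$, then the {\it developing sections\/}
$s_\la=\Phi\,v_\la$ are holomorphic sections of $K^{-r(\la)}\ot V_\la$ on the
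universal cover of $X$. They are equivariant for the monodromy
$\varrho:\pi_1(X)\to\Gc$. The flat bundle with fiber $V_\la$ is filtered by line
bundles $K^j$ with $j\leqslant r(\la)$, and $K^{r(\la)}$ occurs once, as the
image of $s_\la$. The image of $\varrho$ lies in no proper parabolic subgroup.
In particular, all these flat bundles are semisimple.

The first lemma is a form of the Miura transformation.

\begin{lem}\label{lem:miura}
Let $\Phi$ be any formal solution of $\Phi^{-1}\di\Phi=A$ and set
$\tau_i=(\Phi v_i,v_i)$. Then all $\tau_i$ are nonzero, and
\begin{equation}\label{miura}
q_j=Q_j(\di\log\tau_1,\dots,\di\log\tau_n).
\end{equation}
Here $Q_j$ is a universal differential polynomial, homogeneous of weight $d_j$
if $\di^k\log\tau_i$ has weight $k$. Formula \eqref{miura} holds over any
commutative $\CC$-algebra in which the $\tau_i(0)$ are invertible.
\end{lem}

\begin{proof}
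Write the Bruhat decomposition $\Phi=u\,w\,b$ over $\CC((t))$, with
$b\in\check B$ and $u$ in the opposite unipotent subgroup. The element
$(uw)^{-1}\di(uw)$ is a gauge transform of $A$ by $b$, so it has a nonzero
component along each $f_i$. Hence $w\al_i>0$ for all $i$, and $w=1$. Thus
$\tau_i\ne0$. Now remove the factor in $\check N$ from the Gauss decomposition
of $\Phi$ by a gauge transformation. The connection becomes
$\di+p_{-1}+\sum_i(\di\log\tau_i)\,h_i$, which gives \eqref{miura}. The Gauss
decomposition also exists under the assumption of the last sentence.
\end{proof}

Applying the lemma to the solutions $\ga\,\Phi$ with $\ga\in\Gc$ gives two
consequences.
\begin{itemize}
\item[(a)] No vector of $\Gc v_\la$ is orthogonal to all values $s_\la(t)$.
\item[(b)] The Borel subgroups $\Phi(t)\check B\Phi(t)^{-1}$ at two general
points are opposite. Hence only the identity of $\Gc$ fixes all vectors
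$s_\la(t)$.
\end{itemize}

From now on $U\subset X$ denotes an affine open set with an \'etale coordinate
$t$. Fix an oper with coefficients $q_j^0$ and write $q_j=q^0_j+y_j$ with
$y_j\in H^0(X,K^{d_j})$.

\begin{lem}\label{lem:monic}
For each $\la$ there is an identity, valid on $U$ for all opers and all
$\hbar\ne0$,
\begin{equation}\label{monic}
(\hbar\di)^Ns_\la=\sum_{k<N}c_k\,(\hbar\di)^ks_\la,
\end{equation}
where the $c_k$ are polynomials over $\CC[U]$ in $\hbar$ and in the coordinates
of the vectors $\wt y_j=\hbar^{d_j}y_j$.
\end{lem}

\begin{proof}
Conjugation by a constant element of the torus turns $\hbar(\di+A)$ into
$\nabla=\hbar\di+p_{-1}+\sum_j(\hbar^{d_j}q_j^0+\wt y_j)\,p_j$. The vectors
$\nabla^kv_\la$ lie in the Noetherian module $V_\la\ot\CC[U][\hbar,\wt y\,]$, so
one of them is a linear combination of its predecessors.
\end{proof}

\begin{lem}\label{lem:ann}
The flat subbundle $\Nc_\la$ generated by $s_\la$ is irreducible. An oper is
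determined by the annihilators of $s_1,\dots,s_n$ in the ring of algebraic
differential operators on $U$.
\end{lem}

\begin{proof}
Since $\deg K>0$, the section $s_\la$ spans the space of maps from $K^{r(\la)}$
to the flat bundle with fiber $V_\la$. Therefore it lies in a single irreducible
summand of this bundle.

The annihilator of $s_i$ determines $\Nc_i$ together with $s_i$. Consider the
functions $t\mapsto\langle s_i(t),s_{i^*}(t')\rangle$, formed with the invariant
bilinear pairing of $V_i$ and $V_{i^*}$. They are proportional to the functions
$\tau_i$ for the solution $w_0\Phi(t')^{-1}\Phi(t)$, and so they are nonzero. A
flat pairing of $\Nc_i$ and $\Nc_{i^*}$ is unique up to a scalar. Hence the
annihilators determine these $\tau_i$ up to scalars, and \eqref{miura} recovers
the oper.
\end{proof}

\subsection{Matched pairs}

A {\it matched pair\/} consists of two opers $\chi,\chi'$ with developing
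sections $s,s'$ whose monodromies satisfy $\varrho'=(\varrho^\dagger)^{-1}$. We
identify $(s,s')$ with $(\ga s,(\ga^\dagger)^{-1}s')$ for $\ga\in\Gc$. Up to an
inner automorphism, the map $\ga\mapsto(\ga^\dagger)^{-1}$ is the composition of
complex conjugation with the diagram automorphism. Hence $\chi$ is real if and
only if it can be matched with $\chi^*$.

By requiring that $\Phi'=1$ at a base point, we realize the set $\Yc$ of matched
pairs as a closed complex analytic subset of
$\Op(X)\times\overline{\Op(X)}\times\Gc$. Its projection to the first two
factors is proper, because $\Gc$ acts properly on the representations whose
images lie in no proper parabolic subgroup \cite{jm}. The formula
\begin{equation}\label{beta}
\be_\la=(s_\la,s'_\la)
\end{equation}
defines a real analytic section of $|K|^{-2r(\la)}$ on $X$ which depends
holomorphically on the point of $\Yc$. We have $\be_\la\be_\mu=\be_{\la+\mu}$.
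By Lemma~\ref{lem:miura}, the $\be_i$ are nonzero, and \eqref{miura} gives
$\chi$ for $\tau_i=\be_i$ and $\chi'$ for $\tau_i=\bar\be_i$. Furthermore,
$s_i\wedge\di s_i=\Phi\,(v_i\wedge f_iv_i)$, and $v_i\wedge f_iv_i$ is a highest
vector of weight $2\om_i-\al_i$ and norm $1$. This gives the {\it Toda
equations}
\begin{equation}\label{toda}
\be_i\,\di\db\be_i-\di\be_i\,\db\be_i=\prod_{j\ne i}\be_j^{\,m_{ij}},
\qquad i=1,\dots,n.
\end{equation}
Away from the zeros of the $\be_i$, the following converse is due to Leznov and
Saveliev \cite{ls}.

\begin{prop}\label{prop:ls}
Suppose that real analytic sections $\be_i$ of $|K|^{-2r_i}$ satisfy
\eqref{toda} and none of them vanishes identically. Then they come from a unique
matched pair.
\end{prop}

\begin{proof}
Near a point $t_0$ where all $\be_i\ne0$, define a function $h$ with values in
the torus by $\om_i(h)=\be_i$. Equations \eqref{toda} are the compatibility
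conditions for the system
\begin{equation}\label{lax}
F^{-1}\di F=p_{-1}+h^{-1}\di h,\qquad
F^{-1}\db F=-\sum_i\al_i(h)^{-1}e_i.
\end{equation}
Take a solution $F$ and define $F'$ by $F'^\dagger F=h$. Then $F$ and $F'$ are
holomorphic modulo $\check N$, and the vectors $s_\la=Fv_\la$ and
$s'_\la=F'v_\la$ are developing sections of local opers satisfying \eqref{beta}.
Conversely, given any such pair, the Gauss decomposition of $\Phi'^\dagger\Phi$
yields a solution $F\in\Phi\check N$ of \eqref{lax}. So the pair is unique up to
the action of $\Gc$, and this action is free by (b).

Now let $D$ be a small disc about an arbitrary point. Extend the $\be_i$ to
functions $\be_i(t,t')$ on $D\times D$, holomorphic in $t$ and antiholomorphic
in $t'$. Choose $t_0\in D$ as above, so that $\be_i(t,t')=(s_i(t),s'_i(t'))$
near $(t_0,t_0)$. By \eqref{miura} with $\tau_i=\be_i(t,t_0)$, the first oper is
meromorphic on $D$. Hence $s$ can be continued along the paths which avoid its
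poles. Continuation along a loop changes neither $\be$ nor $s'$, so $s$ is
single-valued by the uniqueness just proved.

By (a) and the compactness of the flag variety, there are finitely many points
$t'_l$ near $t_0$ such that $\|s_i(t)\|\leqslant C\sum_l|\be_i(t,t'_l)|$. Thus
$s_i$ is holomorphic on $D$. Let $n_i\geqslant0$ be its order of vanishing at
some point. The identity $\|s_i\wedge\di s_i\|=\prod_j\|s_j\|^{m_{ij}}$ gives
$2n_i\leqslant\sum_jm_{ij}n_j$. The inverse Cartan matrix has positive entries,
so all $n_i=0$. Therefore $s$ defines an oper on the whole of $D$, and the same
applies to $s'$. These local pairs glue by uniqueness.
\end{proof}

\subsection{Operator Schwarz lemma}

Let $\si\,|dt|^2$ be the hyperbolic metric on $X$, normalized by
$\di\db\log\si=\si$. Define positive numbers $b_i$ by the equations
$r_i\,b_i^2=\prod_{j\ne i}b_j^{\,m_{ij}}$.

Let $\Pc$ be a pre-Hilbert space and let $B_i$ be sections of $|K|^{-2r_i}$
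whose values are operators on $\Pc$ with adjoints. We say that they form a {\it
smooth commuting family\/} if two conditions hold. First, the $B_i(x)$ and
$B_i(x)^*$ have derivatives of all orders, which are pairwise commuting
operators on $\Pc$. Second, any product of these operators, applied to a vector,
is a smooth function of the points involved and obeys the Leibniz rule.

\begin{prop}\label{prop:schwarz}
If a smooth commuting family satisfies the Toda equations \eqref{toda}, then
$\|B_i(x)\|\leqslant b_i\,\si(x)^{-r_i}$ for all $i$ and $x$.
\end{prop}

\begin{proof}
Consider the following operator-valued functions on $X$:
\[
\wh B_i=b_i^{-1}\si^{r_i}B_i,\qquad N_i=\wh B_i^*\wh B_i,\qquad
W_i=\prod_{j\ne i}\wh B_j^{\,m_{ij}}.
\]
By \eqref{mij}, the Toda equations take the form
$\wh B_i\,\di\db\wh B_i-\di\wh B_i\,\db\wh B_i=r_i\si(\wh B_i^2+W_i)$. For
$k\geqslant2$ the Leibniz rule then gives
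\begin{equation}\label{lapl}
\di\db N_i^k=k^2N_i^{k-2}\,\di N_i\,\db N_i
+k\,r_i\si\,N_i^{k-2}\big(2N_i^2+\wh B_i^{*2}W_i+\wh B_i^2W_i^*\big).
\end{equation}
The first term on the right has the form $a^*a$. Fix a unit vector $\psi$ and
let $\EE(a)$ be the average of $(a(x)\psi,\psi)$ over $X$ with respect to the
hyperbolic area. This is a positive functional with $\EE(1)=1$. Integrating
\eqref{lapl} we get
\begin{equation}\label{basic}
\EE(N_i^k)\leqslant\big|\EE(N_i^{k-2}\wh B_i^{*2}W_i)\big|.
\end{equation}

We will use the H\"older inequality
\begin{equation}\label{holder}
\EE\Big(\prod_jA_j^{l_j}\Big)\leqslant\prod_j\EE(A_j^l)^{l_j/l},
\qquad l=\sum_jl_j,
\end{equation}
for elements $A_j=a_j^*a_j$ and integers $l_j\geqslant0$. To verify it, take a
tuple with the given sum $l$ which maximizes the left hand side, and among such
tuples maximizes $\sum l_j^2$. Suppose that two entries are positive. By the
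Cauchy--Schwarz inequality, both tuples obtained by moving a unit from one of
these entries to the other are also maximizing, which contradicts the choice. So
the left hand side is always at most $\max_j\EE(A_j^l)$, and \eqref{holder}
follows by rescaling the $A_j$.

For even $k$, the right hand side of \eqref{basic} does not exceed
\[
\EE(N_i^k)^{1/2}\,\EE(N_i^{k-2}W_i^*W_i)^{1/2}\leqslant
\EE(N_i^k)^{1-1/k}\,\EE\big((W_i^*W_i)^{k/2}\big)^{1/k}.
\]
Hence
\begin{equation}\label{nw}
\EE(N_i^k)\leqslant\EE\big((W_i^*W_i)^{k/2}\big).
\end{equation}
Fix a positive integer $L$ such that all $L/r_j$ are integers. Let $d$ be a
positive integer such that all $k_i=d/r_i$ are multiples of $4L$, and set
$\mu=\max_i\EE(N_i^{k_i})$. By \eqref{mij}, the element $(W_i^*W_i)^{k_i/2}$ is
a monomial of degree $(1-1/2r_i)\,d/L$ in the elements $A_j=N_j^{L/r_j}$. Apply
\eqref{holder} with $l=d/L$ and the extra element $A_0=1$. For an index $i$ at
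which the maximum is attained, \eqref{nw} gives $\mu\leqslant\mu^{1-1/2r_i}$.
Thus $\mu\leqslant1$.

Finally, $\|\wh B_i(x)\psi\|^{2k}\leqslant(N_i(x)^k\psi,\psi)$ by \eqref{holder}
for the functional at the point $x$. So the average of
$\|\wh B_i(x)\psi\|^{2k_i}$ is at most $1$, and it remains to let $d\to\infty$.
\end{proof}

The proposition applies to scalar solutions by taking $\Pc=\CC$. In this case,
letting $k\to\infty$ in \eqref{nw}, we also get
\begin{equation}\label{adj}
\sup|\wh\be_i|^2\leqslant\sup|\wh\be_j|\leqslant1
\qquad\text{for adjacent nodes $i$ and $j$.}
\end{equation}

\subsection{Discreteness and decay}

\begin{prop}\label{prop:disc}
The analytic set $\Yc$ is discrete.
\end{prop}

\begin{proof}
Let $Y$ be an irreducible component of $\Yc$, and let $\mathbb F$ be the field
of quotients of bounded holomorphic functions on $Y$. Denote by $\Sigma$ the
Zariski closure of the image of $Y$ under the first projection to $\Op(X)$.

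Take a finite-dimensional space of algebraic differential operators on $U$. Its
intersection with the annihilator of $s_i$ depends rationally on
$\chi\in\Sigma$. The ratios of the Pl\"ucker coordinates of this intersection
are rational functions on $\Sigma$. By Lemma~\ref{lem:ann}, as $i$ and the space
vary, these functions separate the points outside a countable union of proper
subvarieties. Hence they generate the field $\CC(\Sigma)$.

Since $\Nc_i$ is irreducible and $\be_i\ne0$, an operator $P$ annihilates $s_i$
if and only if $\int(P\be_i)\,\varphi=0$ for all test functions $\varphi$ on
$U$. Integration by parts and Proposition~\ref{prop:schwarz} show that these
integrals are bounded holomorphic functions on $Y$. By Cramer's rule, the above
ratios lie in $\mathbb F$. Thus all coordinates of $\chi$ lie in $\mathbb F$.
The same holds for the second projection.

Clearing denominators, we find a nonzero holomorphic function $\Delta$ on $Y$
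such that $|\Delta|\,(1+\|\chi\|+\|\chi'\|)$ is bounded. Since the projection is
proper, $\Delta$ tends to zero at infinity. By the maximum principle, $Y$ is
compact, and so it is a point.
\end{proof}

\begin{prop}\label{prop:decay}
Fix nonzero constants $C_i$. For any sequence of distinct matched pairs
satisfying $\bar\be_i=C_i\,\be_{i^*}$, the sections $\be_i$ tend to zero
uniformly on $X$.
\end{prop}

\begin{proof}
We omit the index of the sequence and pass to subsequences freely. By
\eqref{miura} we have $\chi'=\chi^*$. Hence
$R=\max_j\|y_j\|^{1/d_j}\to\infty$ by Proposition~\ref{prop:disc}. Suppose that
the claim fails. By \eqref{adj}, we may assume that all numbers
$\sup|\wh\be_i|$ are bounded away from zero.

The bounded functions $\be_\la$ satisfy \eqref{monic} with $\hbar=1/R$. On a
disc of radius $\hbar$, rescaled to the unit size, this is an elliptic equation
with bounded holomorphic coefficients. The interior estimates give
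\begin{equation}\label{bern}
\di^k\db^{\,l}\be_\la=O(R^{k+l})
\end{equation}
locally uniformly on $U$.

Let $\be_\la^\infty$ be the weak limit of $\be_\la$. The operators in
\eqref{monic} lie in a finite-dimensional space. Normalizing them and passing to
the limit, we get a nonzero algebraic differential operator which annihilates
$\be_\la^\infty$. So $\be^\infty_\la$ is real analytic outside a finite set. It
is therefore either zero or nonzero almost everywhere.

For $N_i=|\wh\be_i|^2$, formula \eqref{lapl} gives
$\di\db N_i^2=4|\di N_i|^2+O(1)$. Hence $\di N_i$ is bounded in $L^2$, and $N_i$
converges in $L^2$ and almost everywhere. The limit is nonzero by the mean value
inequality, because $\di\db N_i^2$ is bounded below and $\sup N_i$ does not tend
to zero. By \eqref{basic} with $k=2$, the weak limit of $\wh\be_i^{*2}W_i$ is
nonzero as well. Thus $\be^\infty_\la\ne0$ almost everywhere for the weights
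\begin{equation}\label{span}
\la=\om_i+\om_i^*\qquad\text{and}\qquad\la=2\om_i+2\om_i^*-\al_i.
\end{equation}
In particular, $|\be_i|$ has a positive limit almost everywhere.

Set $u_i=R^{-1}\be_i\bar\be_i^2\,\di\be_i$. By \eqref{toda},
\[
\db u_i=2R^{-1}\bar\be_i\,\di\be_i\ \db|\be_i|^2
+R^{-1}\bar\be_i^2\,\be_{2\om_i-\al_i}.
\]
So $u_i$ and $\db u_i$ are locally bounded in $L^2$, and we may assume that
$u_i$ converges almost everywhere. Then $R^{-1}\di\log\be_\la$ converges almost
everywhere to a function $P_\la$, which is linear in $\la$. The locally bounded
functions $R^{-1}\di\be_\la$ tend to zero weakly, and so
$P_\la\,\be_\la^\infty=0$ by Egorov's theorem. The weights \eqref{span} span the
weight space. Hence all $P_\la$ vanish.

Thus $R^{-1}\di\be_i\to0$ locally in $L^2$. Integration by parts and
\eqref{bern} give the same for $R^{-k}\di^k\be_i$ with any $k\geqslant1$. By the
homogeneity in \eqref{miura}, we find that $R^{-d_j}y_j\to0$ in measure on a
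disc. Since the $y_j$ lie in finite-dimensional spaces of holomorphic sections,
this contradicts the definition of $R$.
\end{proof}

\section{Hecke operators}

\subsection{Definition and local integrability}\label{subsec:int}

Set $O=\CC[[t]]$ and let $\Gr=G(\CC((t)))/G(O)$ be the affine Grassmannian. Its
point $\ga$ defines the lattice $\Lambda=\mathrm{Ad}_\ga\Lambda_0$, where
$\Lambda_0=\g(O)$. Let $\Lc$ be the equivariant line bundle on $\Gr$ whose
square has the fibers
$\det(\Lambda/t^N\Lambda_0)\ot\det(\Lambda_0/t^N\Lambda_0)^{-1}$ for large $N$;
see \cite[Sec.~4]{bd}. If $E'$ is the modification of $E$ at $x$ given by $\ga$,
then $\Kc_{E'}=\Kc_E\ot\Lc^2_\ga$.

The tangent space to the $G(O)$-orbit $\Gr^\la$ is
$\Lambda_0/(\Lambda_0\cap\Lambda)$. The residue of the Killing form identifies
its dual with $\Lambda/(\Lambda_0\cap\Lambda)$. This gives an equivariant
isomorphism $\Lc^2\cong K^2_{\Gr^\la}$ on the orbit. So the integrand in
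\eqref{hecke} is a density on $\Gr^\la$ with values in $|\Kc_E|$. Since
$\dim\Gr^\la=2r(\la)$, the operator $H_\la(x)$ depends on the coordinate as a
section of $|K|^{-2r(\la)}$. The construction is symmetric in $E$ and $E'$.
Hence for nonnegative measurable half-densities we have
\begin{equation}\label{adjoint}
\big(H_\la(x)\psi,\varphi\big)=\big(\psi,H_{\la^*}(x)\varphi\big).
\end{equation}

Let $Z_\la$ be a projective resolution of the closure of $\Gr^\la$ which is
equivariant for $G(O)$ and for the rotations of $t$. The closure is normal and
has rational singularities \cite{f3}, and the complement of $\Gr^\la$ in it has
codimension at least two. Therefore the above isomorphism extends to a regular
map
\begin{equation}\label{canon}
\Lc^2\to K_{Z_\la}^2\qquad\text{on }Z_\la.
\end{equation}

\begin{prop}\label{prop:loc}
Let $\psi$ be a continuous half-density on $M$ with compact support. For any
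smooth morphism $Y\to\Bun$ from a smooth variety, the pullback of $\psi$ is
locally integrable on $Y$.
\end{prop}

\begin{proof}
By a partition of unity we may assume that $|\psi|\leqslant|\eta|$, where $\eta$
generates $\Kc$ on a Zariski open set $M'$ containing the support of $\psi$.
Choose a proper birational morphism $\wt Y\to Y$, with $\wt Y$ smooth, which
resolves the rational map from $Y$ to a projective closure of $M$. We also
require that the exceptional locus and the preimage of $\Bun\setminus M$ form a
divisor with normal crossings.

Let $F$ be a component of this divisor which meets the preimage of $M'$. Denote
by $k$ the order of the Jacobian of $\wt Y\to Y$ along $F$. Denote by $m$ the
order of the pole of $\eta$ along $F$, where $\eta$ is regarded as a rational
section of the pullback of $\Kc$ from $Y$. It suffices to prove that
\begin{equation}\label{discrep}
k+1>m/2.
\end{equation}

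Take a general arc $\operatorname{Spec}O\to\wt Y$ transversal to $F$. The maps
to $M$ and to $Y$ give two $G$-bundles $\Ec$ and $\Ec'$ on
$X\times\operatorname{Spec}O$, which are identified away from $t=0$. Thus $\Ec$
is a section $\zeta$ of the bundle over $X$ with fiber $\Gr$ associated with
$\Ec'$. Note that the loop variable is now the parameter of the arc. Suppose
that $\zeta$ generically lies in $\Gr^\mu$. If $\mu=0$, then $\Ec=\Ec'$ and
$m=0$. Otherwise lift $\zeta$ to the bundle with fiber $Z_\mu$, and let $\Tc$ be
the pullback to $X$ of the vertical tangent bundle.

Comparing the determinants of cohomology of $\ad\Ec$ and $\ad\Ec'$, we get
\[
m=\deg\big(\ad\Ec/t^N\ad\Ec'\big)-\deg\big(\ad\Ec'/t^N\ad\Ec'\big)
=\deg\zeta^*\Lc^2
\]
for large $N$. By \eqref{canon} we have $m\leqslant-2\deg\Tc$. The Riemann--Roch
theorem now gives
\begin{equation}\label{rr}
\dim H^1(X,\Tc)\geqslant m/2+(g-1)\dim Z_\mu>m/2.
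\end{equation}

Let $\Theta$ be the pullback of the tangent bundle of $Y$ to the arc. Consider
the composition
\begin{equation}\label{obstr}
\Theta\to H^1(\ad\Ec')\to H^1(X,\Tc).
\end{equation}
The first map is the Kodaira--Spencer map, which is surjective because
$Y\to\Bun$ is smooth. The second is surjective because $\ad\Ec'\to\Tc$ is
generically surjective. The group $G(O)$ acts on $Z_\mu$ through $G(O/t^c)$ for
some $c$, so \eqref{obstr} vanishes on $t^c\Theta$. The vector fields on $\wt Y$
tangent to $F$ span a submodule $\Theta'\subset\Theta$ of codimension $k+1$. We
claim that \eqref{obstr} vanishes on $\Theta'$. Then
$k+1\geqslant\dim H^1(X,\Tc)$, and \eqref{discrep} follows from \eqref{rr}.

To prove the claim, choose \'etale coordinates near a general point of $F$, the
first of which defines $F$. Let $S$ be the smooth variety of the arcs
transversal to $F$ whose coordinates are polynomials of degree at most $c$. Our
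arc is taken to be a general point of $S$. The sections $\zeta$ form a section
over $X\times S$. Its lift to the bundle with fiber $Z_\mu$ is regular outside a
subset of codimension two, and hence over the product of $X$ with a dense open
subset of $S$. So the lifted section deforms along every tangent vector to $S$
at our arc. But \eqref{obstr} is the obstruction to such a deformation, and
these tangent vectors span $\Theta'/t^c\Theta'$. This proves the claim.
\end{proof}

\subsection{Invariant distributions}

By a {\it generalized half-density\/} we mean a compatible family of
distributional sections of $|\Kc|$ on all smooth charts of $\Bun$. If it is
locally integrable, then it is determined by its restriction to $M$.

Let $S\subset\Gr$ be a $G(O)$-stable closed subscheme of finite type. Embed it
into a smooth variety, with the ideal $I$. A distribution on $S$ is a
distribution on the ambient variety annihilated by $I$ and $\bar I$. Let $\mu$
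be a $G(O)$-invariant distribution on $S$ whose test objects are the sections of
$|\Lc|^2$. It defines an operator $T_x(\mu)$ on generalized half-densities as
follows.

Take a coordinate disc $D\subset X$ and use $t-t(x)$ as the coordinate at
$x\in D$. Take a holomorphic family of bundles $E_y$, trivialized over $D$,
which is submersive over the stack of bundles with a level structure of a large
order $N$ at $x$. Let $E'$ be the modification of $E_y$ at $x$ given by
$\ga\in S$. For fixed $\ga$ and $x$ the map $y\mapsto E'$ is a submersion to
$\Bun$, because the map $H^1(\ad E_y(-Nx))\to H^1(\ad E')$ is surjective. Hence
$\psi(E')$ is a distribution in $y$ which depends smoothly on $\ga$ and $x$.
Here the map is extended locally to the ambient variety of $S$, and another
extension gives the same result modulo $I$ and $\bar I$. Applying $\mu$ in the
variable $\ga$ we obtain $T_x(\mu)\psi$. It does not depend on the
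trivializations since $\mu$ is invariant.

By this construction, $T_x(\mu)\psi$ depends smoothly on $x$ and on any
parameters on which $\psi$ depends smoothly. We also have
$T_x(\mu)\,T_x(\mu')=T_x(\mu*\mu')$. Modifications at distinct points commute,
so $T_x(\mu)$ and $T_{x'}(\mu')$ commute for $x\ne x'$. By continuity they
commute for $x=x'$ too.

By \eqref{canon}, we have $H_\la(x)=T_x(\mu_\la)$, where $\mu_\la$ is the direct
image of a smooth density on $Z_\la$. Fubini's theorem shows that this operator
preserves local integrability. On locally integrable half-densities it is given
by the integrals \eqref{hecke}, which converge absolutely almost everywhere.

\subsection{Relations with the Feigin--Frenkel center}

Let $\IC_\la$ be the irreducible right $D$-module on $\Gr$ attached to
$\Gr^\la$. For a finite sum $\mathcal M$ of such modules set
$\Vc(\mathcal M)=\Gamma(\Gr,\mathcal M\ot\Lc^{-1})^{G(O)}$. In particular,
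$\Vc(\IC_0)=\z(\wh\g)$. These spaces are graded by the rotations of $t$. They
also carry an operator $\di$, induced by the vector field on $\Gr$ which moves
the point $x$. We will use the following results of Beilinson and Drinfeld
\cite[Secs~3, 5 and 8]{bd}; see also \cite{ra}.

\begin{thm}[Beilinson--Drinfeld]\label{thm:bd}
{\rm(i)}\quad We have $\z(\wh\g)=\CC[\di^kq_j]$ and
$\Vc(\IC_\la)\cong V_\la\ot\z(\wh\g)$, where $\di$ acts as
$\di+p_{-1}+\sum_jq_jp_j$. The degree of $\di^kq_j$ is $d_j+k$, and a vector of
weight $\nu$ in $V_\la$ has degree $-r(\nu)$. The section $v_\la$ restricts to
an invariant trivialization of $K_{\Gr^\la}\ot\Lc^{-1}$ on the orbit.
\par\noindent
{\rm(ii)}\quad Convolution of sections gives an isomorphism
\[
\Vc(\IC_\la)\ot_{\z(\wh\g)}\Vc(\IC_\mu)\cong\Vc(\IC_\la*\IC_\mu).
\]
It matches the decomposition of $V_\la\ot V_\mu$ into irreducibles with that of
$\IC_\la*\IC_\mu$.\par\noindent
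{\rm(iii)}\quad The action of $\z(\wh\g)$ at a point $x$ on $\Kc^{1/2}$ factors
through the surjection $\z(\wh\g)\to\Ac$ given by restricting opers to the
formal disc at $x$. For each $\chi\in\Op(X)$ the system $a\psi=a(\chi)\psi$,
$a\in\Ac$, is holonomic.
\end{thm}

We also need Kashiwara's theorem on Hermitian duality; see \cite{ka} and
\cite[Ch.~VII]{bj}. Sesquilinear pairings of two regular holonomic right
$D$-modules with values in currents of top degree are the morphisms from the
first module to the Hermitian dual of the second. Under the Riemann--Hilbert
correspondence, the Hermitian dual becomes the complex conjugate of the Verdier
dual. This duality commutes with proper direct images, where pairings are pushed
forward by integrating currents.

In particular, $\IC_\la$ has a unique pairing with itself which extends the
product of holomorphic and antiholomorphic top forms on $\Gr^\la$. There are no
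nonzero pairings between distinct modules $\IC_\la$. For $u,u'\in\Vc(\IC_\la)$
the value of the pairing is an invariant distribution, and we denote the
corresponding operator by $T_x(u,u')$. The pairing is $D$-linear in the first
argument, so that
\begin{equation}\label{deriv}
\di\,T_x(u,u')=T_x(\di u,u'),\qquad\db\,T_x(u,u')=T_x(u,\di u').
\end{equation}
For $z\in\z(\wh\g)$ the operator $T_x(z,1)$ is the quantum Hitchin Hamiltonian
attached to $z$.

With a suitable normalization of $v_\la$ we have $H_\la(x)=T_x(v_\la,v_\la)$.
Indeed, by \eqref{canon} the invariant section of $K_{\Gr^\la}\ot\Lc^{-1}$
extends to $Z_\la$. Its class lies in the zeroth direct image of the $D$-module
$K_{Z_\la}$, twisted by $\Lc^{-1}$. This direct image is a sum of $\IC_\la$ and
some modules $\IC_\nu$ with $\nu<\la$. The class has degree $-r(\la)$, which
does not occur in $\Vc(\IC_\nu)$. So it equals $v_\la$, and its pairing with
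itself is $\mu_\la$.

By pushing forward the product of the pairings on $\IC_\la$ and $\IC_\mu$ we get
a nondegenerate pairing on $\IC_\la*\IC_\mu$. Using the same notation for it, we
have
\begin{equation}\label{prod}
T_x(u,u')\,T_x(w,w')=T_x(u\ot w,\,u'\ot w').
\end{equation}
Distinct isotypic components of $\IC_\la*\IC_\mu$ are orthogonal. On a component
of multiplicity one, the pairing is a nonzero multiple of the standard one. Thus
the operators $T_x(u,u')$ span a commutative algebra $\Rc_x$ of at most
countable dimension.

\begin{prop}\label{prop:rel}
The following hold on generalized half-densities.\par\noindent
{\rm(i)}\quad $H_\la(x)H_\mu(x)$ is a nonzero constant multiple of
$H_{\la+\mu}(x)$. Suitable nonzero constant multiples $B_i$ of the $H_i$ satisfy
the Toda equations \eqref{toda}. None of these constants depends on $X$ or
$x$.\par\noindent
{\rm(ii)}\quad $H_\la$ satisfies \eqref{monic} with $\hbar=1$, where
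$c_k\in\Ac\ot\CC[U]$.\par\noindent
{\rm(iii)}\quad In the localization of $\Rc_x$ at $B_1(x)\cdots B_n(x)$ we have
\[
T_x(q_j,1)=Q_j(\di\log B_1,\dots,\di\log B_n).
\]
{\rm(iv)}\quad For each $i$, the operators $\di^kB_i(x)$ with $k\geqslant0$
generate the unit ideal of $\Rc_x$.
\end{prop}

\begin{proof}
The first claim in (i), which is known from \cite{bk}, \cite{efk2}, is a case of
\eqref{prod}. By \eqref{deriv} and \eqref{prod},
\[
2\big(H_i\,\di\db H_i-\di H_i\,\db H_i\big)=T_x(u,u),\qquad
u=v_i\ot f_iv_i-f_iv_i\ot v_i.
\]
Here $u$ is a highest vector of the component $V_{2\om_i-\al_i}$, which has
multiplicity one. So the Toda equations hold with nonzero constant factors on
the right. These are removed by rescaling, since the Cartan matrix is
invertible.

Define $\xi_\la\in V_\la^*\ot\Rc_x$ by $\xi_\la(u)=T_x(u,v_\la)$. By
\eqref{prod}, the map $u\mapsto T_x(u,v_\la)$ is linear over $\z(\wh\g)$. So
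\eqref{deriv} gives
\begin{equation}\label{taylor}
\sum_{k\geqslant0}\di^kH_\la(x)\,\frac{t^k}{k!}=\xi_\la\big(\Phi(t)\,v_\la\big),
\end{equation}
where $\Phi$ is the formal solution for the universal oper with $\Phi(0)=1$.
This implies (ii).

By \eqref{prod} and the orthogonality, the functional $\xi_i\ot\xi_j$ vanishes
on all components of $V_i\ot V_j$ other than the highest one. By Kostant's
theorem (see \cite[Sec.~3.5]{bku}), these quadratic relations generate the ideal
of the closure of the set of tuples $\big((\ga\,\cdot\,,v_i)\big)_i$ with
$\ga\in\Gc$. A point of this closure belongs to the set itself if all its
components are nonzero. The open subscheme where all $\xi_i(v_i)$ are invertible
is isomorphic to $\check B$ via $\ga$. Hence over the localization in (iii), the
series \eqref{taylor} with $\la=\om_i$ are the functions $\tau_i$ for a solution
$\ga\Phi$. Now (iii) follows from Lemma~\ref{lem:miura}.

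If (iv) fails, then some character $\kappa:\Rc_x\to\CC$ annihilates all
$\di^kB_i(x)$. Let $\sum_au_a\ot w_a$ be a nonzero invariant in
$V_j\ot V_{j^*}$. By \eqref{prod}, the bilinear form
\[
(u,w)\mapsto\sum_a\kappa\big(T_x(u,u_a)\big)\,\kappa\big(T_x(w,w_a)\big)
\]
is a nonzero multiple of the invariant pairing. Hence the form
$\kappa(T_x(u,u'))$ on $V_j$ is nondegenerate, and $\kappa(\xi_j)\ne0$ for all
$j$. Therefore $\kappa(\xi_j)=(\ga\,\cdot\,,v_j)$ for some $\ga\in\Gc$. By
Lemma~\ref{lem:miura}, the image under $\kappa$ of the series \eqref{taylor}
with $\la=\om_i$ is nonzero. This is a contradiction.
\end{proof}

\section{Proof of the Main Theorem}

Every real oper $\chi$ gives a point of $\Yc$ over $(\chi,\chi^*)$. The
projection of $\Yc$ to pairs of opers is proper, so part (i) follows from
Proposition~\ref{prop:disc}.

\subsection{Boundedness}

Let $\psi$ be a smooth half-density on $M$ with compact support. By
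Proposition~\ref{prop:loc}, both $\psi$ and $|\psi|$ are locally integrable on
$\Bun$. So is the half-density
\begin{equation}\label{vec}
H_{\la_1}(x_1)\cdots H_{\la_k}(x_k)\,\psi.
\end{equation}
Write $H$ for this product of operators and $H^*$ for the product with each
$\la_l$ replaced by $\la_l^*$. By \eqref{adjoint},
\[
\big\|H|\psi|\big\|^2=\big(H^*H|\psi|,|\psi|\big)<\infty,
\]
so \eqref{vec} belongs to $\Hc$. In the same way, the inner product of two such
vectors is the value on a test function of a distribution which depends smoothly
on all the points involved. Hence \eqref{vec} is a smooth function of
$x_1,\dots,x_k$ with values in $\Hc$.

Let $\Pc$ be the span of all vectors \eqref{vec} with $k\geqslant0$ and their
derivatives. The Hecke operators and their derivatives preserve $\Pc$ and have
adjoints given by \eqref{adjoint}. By Proposition~\ref{prop:rel}(i), the $B_i$
form a smooth commuting family on $\Pc$ which satisfies \eqref{toda}.
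Proposition~\ref{prop:schwarz} now shows that all $H_\la(x)$ are bounded on
$\Pc$, uniformly in $x$. Their kernels are positive. By Fatou's lemma, the
integrals \eqref{hecke} converge absolutely almost everywhere for every
$\psi\in\Hc$ and give the bounded extensions.

We also find that every $\psi\in\Hc$ is locally integrable on $\Bun$. Indeed,
$(H_\la(x)|\psi|,\varphi)$ is finite for all test half-densities
$\varphi\geqslant0$. The map $(E,E')\mapsto E'$ on the space of modifications of
type $\la$ is smooth. So $\psi$ is integrable near any bundle $E'$ which is a
modification at $x$ of some $E\in M$. Every bundle has this property, since all
$G$-bundles are trivial on $X\setminus\{x\}$ by \cite{ds}.

Thus Proposition~\ref{prop:rel} applies to all elements of $\Hc$. By its part
(iv), a vector annihilated by $B_i(x)$ for all $x$ is zero. This proves part
(ii) of the theorem except for the compactness.

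\subsection{Spectral decomposition}

Let $\psi$ be a smooth half-density with compact support, and consider the
closed subspace generated from it by the Hecke operators. By the spectral
theorem we can identify this subspace with a space $L^2(\Omega,\nu)$ so that
$\psi=1$ and $B_i(x)$ is the multiplication by a function $\be_i(x)$ on
$\Omega$.

The map $x\mapsto\be_i(x)\in L^2(\Omega,\nu)$ is smooth. By the Sobolev
embedding and Fubini's theorem, we may assume that $\be_i$ is smooth in $x$ at
almost every point of $\Omega$. Apply the operator identities to $\psi$ for a
countable dense set of points $x$. We find that, almost everywhere on $\Omega$,
the sections $\be_i$ satisfy \eqref{toda} and the relations
$\bar\be_i=C_i\,\be_{i^*}$ with fixed nonzero constants $C_i$.

Next we show that they are real analytic. Write the equation of
Proposition~\ref{prop:rel}(ii) for $B_i$ with $c_k=\sum_la_l\ot c_{kl}$, where
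$a_l\in\Ac$ and $c_{kl}\in\CC[U]$. Integrate it against a test function on $U$,
apply it to an arbitrary vector of $L^2(\Omega,\nu)$, and pair the result with
$\psi$. Letting the test function run over a countable dense set, we get
\[
\di^N\be_i=\sum_{k<N}\sum_l\bar\theta_l\,c_{kl}\,\di^k\be_i
\]
almost everywhere on $\Omega$. Here $\theta_l$ is the projection to
$L^2(\Omega,\nu)$ of the image of $\psi$ under the formal adjoint of $a_l$. This
is an elliptic equation in $x$ with analytic coefficients, which proves the
claim.

If one of the $\be_i$ vanishes identically in $x$, then so do all of them, by
\eqref{adj}. This happens only on a subset of $\Omega$ of measure zero, because
the common kernel of the $B_i(x)$ is zero. So by Proposition~\ref{prop:ls}, at
almost every point of $\Omega$ the sections $\be_i$ come from a matched pair. By
Proposition~\ref{prop:disc} there are only countably many such pairs. Therefore
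$\psi$ is a sum of joint eigenvectors. Since the vectors $\psi$ are dense, $\Hc$
is the orthogonal sum of joint eigenspaces $\Hc_\be$ labeled by matched pairs
with $\bar\be_i=C_i\,\be_{i^*}$. For such a pair $\chi'=\chi^*$ by
\eqref{miura}, and so $\chi$ is real.

Let $\varphi\in\Hc_\be$, and let $x$ run over a disc on which all $\be_i\ne0$.
The operators $\di^kB_i(x)$ act on the module $\Rc_x\varphi$ as the scalars
$\di^k\be_i(x)$. By Proposition~\ref{prop:rel}(iii) and \eqref{miura}, the
operator $T_x(q_j,1)$ acts on $\varphi$ as the coefficient $q_j(x)$ of the oper
$\chi$. These operators and their derivatives generate $\Ac$. Hence
$a\varphi=a(\chi)\varphi$ for all $a\in\Ac$.

The Hecke operators have real kernels, so $\bar\varphi$ is also a joint
eigenvector and satisfies a system of the same kind. By
Theorem~\ref{thm:bd}(iii), both systems are flat connections of finite rank on a
dense Zariski open subset of $M$. On this subset $\varphi$ is real analytic, and
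on each connected component it is determined by a jet of a fixed order at one
point. There are finitely many components, and so $\dim\Hc_\be<\infty$.

Only finitely many matched pairs lie over $(\chi,\chi^*)$. Taking $\Hc_\chi$ to
be the sum of the corresponding spaces $\Hc_\be$, we obtain parts (iii) and
(iv). Finally, by Proposition~\ref{prop:decay} the eigenvalues of $B_i(x)$ on
the finite-dimensional spaces $\Hc_\be$ tend to zero. So the operators $B_i(x)$
are compact, and hence so are all $H_\la(x)$ with $\la\ne0$. This completes the
proof of the Main Theorem.

\subsection{Corollaries}

Propositions~\ref{prop:schwarz} and \ref{prop:decay} also give a bound which is
uniform in the curve.

\begin{cor}
The operator $H_\la(x)$ is norm continuous in $x$, and
$\|H_\la(x)\|\leqslant C\,\si(x)^{-r(\la)}$ with a constant $C$ depending only
on $G$ and $\la$.\qed
\end{cor}

Now let $S_1,\dots,S_n$ be a complete set of Segal--Sugawara vectors for $\g$.
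In types $B$, $C$ and $D$ one can take the traces over the Brauer symmetrizer
constructed in \cite{m}, together with the Pfaffian in type $D$. Denote by
$S_l(x)$ the corresponding Hamiltonians for $x$ in a fixed coordinate disc.
Their derivatives at one point generate $\Ac$, so the Main Theorem has the
following consequence.

\begin{cor}
The space $\Hc$ has an orthonormal basis of joint eigenfunctions of the
operators $S_l(x)$. For any constant $C$, only finitely many basis vectors have
all their eigenvalues bounded by $C$ on the disc.\qed
\end{cor}

\begin{thebibliography}{99}

\bibitem{ah} L. V. Ahlfors, {\it An extension of Schwarz's lemma}, Trans. Amer.
Math. Soc. {\bf 43} (1938), 359--364.

\bibitem{ba} S. Baba, {\it Bers' simultaneous uniformization and the
intersection of Poincar\'e holonomy varieties}, Geom. Funct. Anal. {\bf 33}
(2023).

\bibitem{bd} A. Beilinson and V. Drinfeld, {\it Quantization of Hitchin's
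integrable system and Hecke eigensheaves}, preprint.

\bibitem{bj} J.-E. Bj\"ork, {\it Analytic $D$-modules and applications}, Kluwer,
1993.

\bibitem{bk} A. Braverman and D. Kazhdan, {\it Some examples of Hecke algebras
for two-dimensional local fields}, Nagoya Math. J. {\bf 184} (2006), 57--84.

\bibitem{bkp} A. Braverman, D. Kazhdan and A. Polishchuk, {\it Schwartz
$\kappa$-densities for the moduli of rank $2$ bundles on a curve over a local
field}, preprint, 2024.

\bibitem{bku} M. Brion and S. Kumar, {\it Frobenius splitting methods in
geometry and representation theory}, Birkh\"auser, 2005.

\bibitem{cm} A. V. Chervov and A. I. Molev, {\it On higher order Sugawara
operators}, Int. Math. Res. Not. (2009), 1612--1635.

\bibitem{ct} A. Chervov and D. Talalaev, {\it Quantum spectral curves, quantum
integrable systems and the geometric Langlands correspondence},
arXiv:hep-th/0604128.

\bibitem{ds} V. Drinfeld and C. Simpson, {\it $B$-structures on $G$-bundles and
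local triviality}, Math. Res. Lett. {\bf 2} (1995), 823--829.

\bibitem{elm} L. Ein, R. Lazarsfeld and M. Musta\c t\u a, {\it Contact loci in
arc spaces}, Compos. Math. {\bf 140} (2004), 1229--1244.

\bibitem{efk1} P. Etingof, E. Frenkel and D. Kazhdan, {\it An analytic version
of the Langlands correspondence for complex curves}, Proc. Sympos. Pure Math.
{\bf 103.2}, Amer. Math. Soc., 2021, 137--202.

\bibitem{efk2} P. Etingof, E. Frenkel and D. Kazhdan, {\it Hecke operators and
analytic Langlands correspondence for curves over local fields}, Duke Math. J.
{\bf 172} (2023), 2015--2071.

\bibitem{efk3} P. Etingof, E. Frenkel and D. Kazhdan, {\it Analytic Langlands
correspondence for $PGL_2$ on $\mathbb P^1$ with parabolic structures over local
fields}, Geom. Funct. Anal. {\bf 32} (2022), 725--831.

\bibitem{f1} G. Faltings, {\it Real projective structures on Riemann surfaces},
Compositio Math. {\bf 48} (1983), 223--269.

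\bibitem{f2} G. Faltings, {\it Stable $G$-bundles and projective connections},
J. Algebraic Geom. {\bf 2} (1993), 507--568.

\bibitem{f3} G. Faltings, {\it Algebraic loop groups and moduli spaces of
bundles}, J. Eur. Math. Soc. {\bf 5} (2003), 41--68.

\bibitem{ff} B. Feigin and E. Frenkel, {\it Affine Kac--Moody algebras at the
critical level and Gelfand--Dikii algebras}, Int. J. Mod. Phys. A {\bf 7},
Suppl. 1A (1992), 197--215.

\bibitem{ffr} B. Feigin, E. Frenkel and N. Reshetikhin, {\it Gaudin model, Bethe
ansatz and critical level}, Comm. Math. Phys. {\bf 166} (1994), 27--62.

\bibitem{jm} D. Johnson and J. Millson, {\it Deformation spaces associated to
compact hyperbolic manifolds}, Progr. Math. {\bf 67}, Birkh\"auser, 1987,
48--106.

\bibitem{ka} M. Kashiwara, {\it Regular holonomic $D$-modules and distributions
on complex manifolds}, Adv. Stud. Pure Math. {\bf 8} (1987), 199--206.

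\bibitem{kl} D. Klyuev, {\it Analytic Langlands correspondence for $PGL_2(\CC)$
on a genus one curve with parabolic structures}, preprint.

\bibitem{ls} A. N. Leznov and M. V. Saveliev, {\it Group-theoretical methods for
integration of nonlinear dynamical systems}, Birkh\"auser, 1992.

\bibitem{m} A. I. Molev, {\it Feigin--Frenkel center in types $B$, $C$ and $D$},
Invent. Math. {\bf 191} (2013), 1--34.

\bibitem{ra} S. Raskin, {\it A geometric proof of the Feigin--Frenkel theorem},
Represent. Theory {\bf 16} (2012), 489--512.

\bibitem{ry} L. Rybnikov, {\it A proof of the Gaudin Bethe Ansatz conjecture},
Int. Math. Res. Not. (2020), 8766--8785.

\bibitem{t} J. Teschner, {\it Quantisation conditions of the quantum Hitchin
system and the real geometric Langlands correspondence}, in: Geometry and
Physics, Vol.~I, Oxford Univ. Press, 2018, 347--375.

\end{thebibliography}

\end{document}
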